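# BFGS minimizes every self-concordant function with a near-optimal number of gradient evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unmodified BFGS method with an Armijo–Wolfe line search has polynomial complexity on all self-concordant functions. In dimension $n$ with initial gap $\Delta$, it uses $\tilde O(n+n\Delta)+O(\log\frac1\varepsilon)$ evaluations, plus a term logarithmic in the relative eigenvalues of the initial matrix. On this class, earlier bounds are exponential in $\Delta$. We also show that every deterministic first-order method needs $\Omega(n\Delta/\log n)$ evaluations once $\Delta\ge C\log n$. So BFGS is optimal up to logarithmic factors.

## 1. Introduction

Let $\Omega\subseteq\mathbb R^n$ be open and convex. A $C^3$ function $f:\Omega\to\mathbb R$ is *self-concordant* if $\nabla^2f\succ0$, $f\to\infty$ at $\partial\Omega$, and
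$$|D^3f(x)[h,h,h]|\le2\|h\|_x^3,\qquad \|h\|_x^2:=h^T\nabla^2f(x)h .$$
We assume $f^*=\inf f>-\infty$ and put $\Delta=f(x_0)-f^*$. The Newton decrement is $\lambda(x)=(\nabla f(x)^T\nabla^2f(x)^{-1}\nabla f(x))^{1/2}$.

Interior-point theory rests on the theorem of Nesterov and Nemirovskii [14] that damped Newton minimizes every such function in $O(\Delta+\log\log\frac1\varepsilon)$ steps. We settle whether the standard quasi-Newton method also has a polynomial bound on this class.

Write $f_k=f(x_k)$, $g_k=\nabla f(x_k)$ and $H_k=B_k^{-1}$. From $x_0\in\Omega$ and $B_0\succ0$, BFGS computes
$$s_k=-\alpha_kH_kg_k,\qquad x_{k+1}=x_k+s_k\in\Omega,\qquad y_k=g_{k+1}-g_k,$$
$$B_{k+1}=B_k-\frac{B_ks_ks_k^TB_k}{s_k^TB_ks_k}+\frac{y_ky_k^T}{y_k^Ts_k}.$$
It stops if $g_k=0$. For fixed $0<c_1<c_2<1$, the step sizes $\alpha_k>0$ satisfy
$$f_{k+1}\le f_k+c_1g_k^Ts_k,\qquad g_{k+1}^Ts_k\ge c_2g_k^Ts_k. \tag{W}$$

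### Previous results

- Powell [15] and Byrd–Nocedal [1] proved global convergence on smooth convex and strongly convex problems. Gao and Goldfarb [4] proved asymptotic superlinear convergence for self-concordant functions, with an adaptive step. Rodomanov and Nesterov [17] gave explicit local rates.
- Jin–Jiang–Mokhtari [6], Rodomanov [16] and Yu–Gao–Luo [20] gave explicit global bounds that are polynomial in the condition number. Ding–Jin–Yang–Zhou [2] drop strong convexity but require a Lipschitz gradient.
- The closest result is due to Jin and Mokhtari [7]. They assume *strong* self-concordance: $\nabla^2f(x)-\nabla^2f(y)\preceq M\|x-y\|_z\nabla^2f(y)$ for all $x,y,z$. They obtain $O(\psi+(1+M^2\Delta)^2\log(\Delta/\varepsilon))$ iterations, and faster rates in later phases. Here $\psi=\operatorname{tr}\bar B-n-\log\det\bar B$ for a normalized initial matrix $\bar B$.
- Purpose-built first-order algorithms have polynomial guarantees. Examples are cutting-plane methods and Vladu's interior-point method [18]. Those guarantees do not apply to BFGS.

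The BFGS bounds above are not polynomial for logarithmic barriers. Already for $f(x)=\sum_i(x_i-\log x_i)$, both the condition number and $M$ are $e^{\Omega(\Delta)}$ on the initial sublevel set.

### New results

Let $\Psi_k=\sum_i|\log b_i|$, where the $b_i$ are the eigenvalues of $\nabla^2f(x_k)^{-1}B_k$. Constants denoted by $C$, $O(\cdot)$ or $\lesssim$ depend only on $c_1,c_2$.

**Theorem 1.** Let $f$ be self-concordant and $0<\varepsilon\le\frac12$. For every $x_0$, every $B_0\succ0$ and all steps satisfying (W), BFGS reaches $\lambda(x_k)\le\varepsilon$, and hence $f_k-f^*\le\varepsilon^2$, within
$$O\Big(n+n\Delta\log^2(2+n\Delta)+\Psi_0+\log\tfrac1\varepsilon\Big)\tag{1}$$
iterations. With the standard doubling and bisection line search, (1) also bounds the total number of function and gradient evaluations.

**Theorem 2.** There are absolute constants $c,C>0$ with the following property. Let $n\ge3$ and $\Delta\ge C\log n$. Take any deterministic algorithm that is given $\Omega$, $x_0$, $\nabla^2f(x_0)$ and $\Delta$, and queries values and gradients. Then there is a self-concordant $f$ with $f(x_0)-f^*\le\Delta$ such that $f-f^*>1$ at each of the first $cn\Delta/\log n$ queries.

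In particular, BFGS with $B_0=\nabla^2f(x_0)$ is within a factor $O(\log n\cdot\log^2(n\Delta))$ of optimal for reaching a constant gap.

The main tool is a structural fact that depends on neither the dimension nor the matrices $B_k$: BFGS cannot travel far along a level set.

**Theorem 3 (confinement).** There is a constant $\theta>0$ such that the following holds. Let $a<b$, $L=\log(b-a+2)$ and $F=f_a-f_b$. If $L\sqrt F\le\theta$, then $\|x_k-x_a\|_{x_a}\lesssim L\sqrt F$ for all $a\le k\le b$.

### A related analysis

Gondzio and Sobral [5] analyze an interior-point method for linear programming that alternates Newton and Broyden steps. They view a secant step as a solve with a *frozen* Jacobian and a perturbed right-hand side. They then bound the *composite* direction, the sum of the steps since the Jacobian was frozen, in the frozen scaling.

Their work prompted our question, and our analysis loosely resembles theirs. BFGS never takes a Newton step, so the frozen matrix exists only in the analysis. Section 3 bounds the composite direction of arbitrarily many steps. Section 4 treats each secant equation as a perturbed equation for the frozen Hessian. The formulas of [5] are specific to Broyden's update, so both parts need new proofs.

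## 2. Preliminaries

We write $|\cdot|$ for the Euclidean and spectral norms, and $\|v\|_A^2=v^TAv$. Matrices $A,A'$ are *within a factor* $E$ if $E^{-1}A\preceq A'\preceq EA$. We use three standard facts [13, §5.1–5.2].

- **(S1)** $|D^3f(x)[h,v,v]|\le2\|h\|_x\|v\|_x^2$. Consequently, on a segment $x+th$, $0\le t\le1$, with $\rho(t)=\|h\|_{x+th}$, the function $1/\rho$ is 1-Lipschitz, and any two Hessians are within a factor $\exp(2\int_0^1\rho)$.
- **(S2)** If $r=\|x'-x\|_x<1$, then $x'\in\Omega$, and the Hessians at $x$ and $x'$ are within a factor $(1-r)^{-2}$.
- **(S3)** With $\lambda=\lambda(x)$, we have $\lambda-\log(1+\lambda)\le f(x)-f^*$. If $\lambda\le\frac12$, then $f(x)-f^*\le\lambda^2$.

Define
$$\gamma_k=g_k^TH_kg_k,\qquad \delta_k=-g_k^Ts_k=\alpha_k\gamma_k,\qquad \sigma_k=y_k^Ts_k,$$
$$\hat s_k=s_k/\sqrt{\sigma_k},\qquad \hat y_k=y_k/\sqrt{\sigma_k},\qquad G_k=\int_0^1\nabla^2f(x_k+ts_k)\,dt .$$
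Then $G_k\hat s_k=\hat y_k$ and $\hat y_k^T\hat s_k=1$. Convexity and (W) give
$$c_1\delta_k\le f_k-f_{k+1}\le\delta_k,\qquad \sigma_k\ge(1-c_2)\delta_k,\qquad \sum_k\delta_k\le\Delta/c_1. \tag{2}$$

**Lemma 4.** Let $E_k=e^{2\delta_k+4}$. Any two Hessians on $[x_k,x_{k+1}]$ are within a factor $E_k$. Both $\sigma_k$ and $\|s_k\|_{x_k}^2$ are at most $2E_k\delta_k$.

*Proof.* Let $\rho(t)=\|s_k\|_{x_k+ts_k}$, $r=\rho(1)$ and $\delta=\delta_k$. Taylor's formula gives
$$\int_0^1(1-t)\rho(t)^2dt=f_{k+1}-f_k+\delta\le\delta.$$
By (S1), $\rho(1-u)\ge r/(1+ur)$. Hence $\delta\ge\int_0^1\frac{ur^2}{(1+ur)^2}du\ge\log(1+r)-1$.

Put $h=1/(2+2r)$. By (S1), $\rho\le2r$ on $[1-h,1]$, so $\int_{1-h}^1\rho\le1$. By Cauchy–Schwarz,
$$\int_0^{1-h}\rho\le\sqrt{\delta\log(1/h)}\le\sqrt{\delta(\delta+2)}\le\delta+1.$$
The first claim now follows from (S1). Since $\min\rho^2\le2\delta$, we get $\max\rho^2\le2E_k\delta$. Finally, $\sigma_k=\int_0^1\rho^2$. ∎

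We also need two algebraic identities. The matrix $B_k'=B_k-g_kg_k^T/\gamma_k$ is positive semidefinite, $B_k's_k=0$, and $B_{k+1}=B_k'+\hat y_k\hat y_k^T$. So for every $z$,
$$\|x_{k+1}-z\|_{B_{k+1}}^2=\|x_k-z\|_{B_k}^2-\frac{(g_k^T(x_k-z))^2}{\gamma_k}+\big(\hat y_k^T(x_{k+1}-z)\big)^2. \tag{3}$$
Xie [19] uses this identity, with $z$ a minimizer, to study nonsmooth functions.

The inverse update $H_{k+1}=(I-\hat s_k\hat y_k^T)H_k(I-\hat y_k\hat s_k^T)+\hat s_k\hat s_k^T$ gives
$$\|w+\tau\hat y_k\|_{H_{k+1}}^2=\|w\|_{H_k}^2+\tau^2\qquad\text{if }w^Ts_k=0,\ \tau\in\mathbb R. \tag{4}$$

## 3. The composite direction: proof of Theorem 3

Choose coordinates in which $\nabla^2f(x_a)=I$. Take $\theta\le1$, so that $F\le1$. By (2) and Lemma 4, the quantities $\sigma_k$, $\delta_k$ and $f_k-f_{k+1}$ are comparable up to constants for $a\le k<b$. Thus $S:=\sum_{a\le k<b}\sigma_k$ is comparable to $F$.

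It suffices to prove the theorem under the extra assumption that $x_a,\dots,x_b$ lie in the ball $\mathcal B=\{|x-x_a|\le\frac14\}$. The assumption then follows by induction on $b$. Indeed, for small $\theta$ the result for $b-1$ puts the earlier iterates within $\frac18$ of $x_a$, and Lemma 4 with (S2) gives $|s_{b-1}|\le\frac18$.

On $\mathcal B$ we have $\frac12I\preceq\nabla^2f\preceq2I$ by (S2), and $\nabla^2f$ is 6-Lipschitz by (S1).

For a block of steps $[i,j)\subseteq[a,b)$, put
$$S_{ij}=\sum_{i\le k<j}\sigma_k,\qquad T_{ij}=\sum_{i<k<j}\frac1{\gamma_k}.$$
Call the block *tame* if $S_{ij}T_{ij}\le\frac14$. A single step is always tame. In Steps 1–3 we fix a tame block $[i,j)$.

### Step 1. Approximate conjugacy

Let $U$ be the matrix indexed by $[i,j)$ with $U_{lk}=\hat y_l^T\hat s_k$ for $l<k$, and $U_{lk}=0$ otherwise. We claim that
$$|U|\le1/(1-c_2). \tag{5}$$

Given $\xi\in\mathbb R^{[i,j)}$, define for $k\in[i,j)$
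$$e_k=\sum_{i\le l<k}\xi_l\hat y_l,\qquad p_k=e_k^TH_kg_k/\gamma_k,\qquad w_k=e_k-p_kg_k .$$
Then $w_k^TH_kg_k=0$, so $w_k^Ts_k=0$. Also $p_i=0$ and $w_i=0$. For $i\le k<j-1$,
$$w_{k+1}+(p_{k+1}-p_k)g_{k+1}=e_{k+1}-p_kg_{k+1}=w_k+(\xi_k-p_k\sqrt{\sigma_k})\hat y_k .$$
Taking $H_{k+1}$-norms and using (4),
$$\|w_{k+1}\|^2_{H_{k+1}}+\gamma_{k+1}(p_{k+1}-p_k)^2=\|w_k\|_{H_k}^2+(\xi_k-p_k\sqrt{\sigma_k})^2 .$$

Let $P=(\sum_kp_k^2\sigma_k)^{1/2}$. Summing gives $\sum_k\gamma_{k+1}(p_{k+1}-p_k)^2\le(|\xi|+P)^2$. By Cauchy–Schwarz, every $p_k^2$ is at most $T_{ij}(|\xi|+P)^2$. Hence $P^2\le\frac14(|\xi|+P)^2$, that is, $P\le|\xi|$.

Finally, $(U^T\xi)_k=e_k^T\hat s_k=-p_k\delta_k/\sqrt{\sigma_k}$. So (2) gives $|U^T\xi|\le P/(1-c_2)$, which proves (5).

### Step 2. Displacement inside a tame block

For $i\le l<m\le j$, strong convexity and the inequality $f_{k+1}-f_k\le g_{k+1}^Ts_k$ give
$$\tfrac14|x_m-x_l|^2\le f_m-f_l-g_l^T(x_m-x_l)\le\sum_{k=l}^{m-1}(g_{k+1}-g_l)^Ts_k=v^T(I+U)v .$$
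Here $v_k=\sqrt{\sigma_k}$ for $k\in[l,m)$ and $v_k=0$ otherwise. By (5),
$$|x_m-x_l|^2\lesssim S_{lm}. \tag{6}$$

### Step 3. A Bessel inequality

We prove that for every $z$,
$$\sum_{i\le k<j}\big(\hat y_k^T(x_{k+1}-z)\big)^2\lesssim|x_i-z|^2+L^2S_{ij}. \tag{7}$$

The proof uses a dyadic decomposition, as in the Rademacher–Menshov inequality. Call a sequence of vectors or symmetric matrices indexed by $[i,j)$ a *layer* if it has a constant value $V_R$ on each cell $R$ of some partition of $[i,j)$ into intervals, and $\sum_R|V_R|^2\lesssim S_{ij}$.

Let $A=\nabla^2f(x_i)$. Each of the sequences $x_{k+1}-x_i$ and $G_k-A$ is a sum of $O(L)$ layers. To see this, put $k_\ell=i+2^\ell\lfloor(k-i)/2^\ell\rfloor$ and $h=\lceil\log_2(j-i)\rceil$. Then
$$x_{k+1}-x_i=s_k+\sum_{0\le\ell<h}(x_{k_\ell}-x_{k_{\ell+1}}),$$
$$G_k-A=\big(G_k-\nabla^2f(x_k)\big)+\sum_{0\le\ell<h}\big(\nabla^2f(x_{k_\ell})-\nabla^2f(x_{k_{\ell+1}})\big).$$
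For the first terms, use singleton cells. At level $\ell$, use the cells on which $k_\ell$ is constant. The interval $[k_{\ell+1},k_\ell)$ is either empty or the preceding cell, so these intervals are disjoint for different cells. The layer bound follows from (6) and the Lipschitz continuity of the Hessian.

Let $\beta$ be the operator norm of $\xi\mapsto\sum_k\xi_k\hat s_k$. Fix $\xi$ with $|\xi|=1$ and put $u_k=\sum_{k\le l<j}\xi_l\hat s_l$, so that $|u_k|\le\beta$. Since $G_k\hat s_k=\hat y_k$,
$$\sum_{i\le k<j}\big(u_k^TG_ku_k-u_{k+1}^TG_ku_{k+1}\big)=1+2\xi^TU\xi\le C .$$

Write $G_k$ as $A$ plus its layers. The contribution of $A$ telescopes to $u_i^TAu_i\ge\frac12|u_i|^2$. The contribution of a layer telescopes within each cell. With $\xi_R$ the restriction of $\xi$ to $R$, its absolute value is therefore at most
$$\sum_R\beta|\xi_R|\cdot|V_R|\cdot2\beta\lesssim\beta^2\sqrt S .$$
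Maximizing over $\xi$ gives $\frac12\beta^2\le C+CL\sqrt S\,\beta^2$. For small $\theta$ this implies $\beta\lesssim1$.

The same decomposition gives
$$\Big|\sum_k\xi_k\hat y_k\Big|=\Big|\sum_k\xi_kG_k\hat s_k\Big|\le2\beta+CL\sqrt S\,\beta\lesssim1 .$$
By duality, $\sum_k(\hat y_k^Td)^2\lesssim|d|^2$ for every vector $d$.

Apply this with $d=x_i-z$, and also on each cell of each layer of $x_{k+1}-x_i$. The triangle inequality in $\ell_2$ bounds the square root of the left side of (7) by $C|x_i-z|+CL\sqrt{S_{ij}}$. This proves (7).

### Step 4. Chaining the blocks

Partition $[a,b)$ greedily into maximal tame blocks, with endpoints $a=i_0<\dots<i_m=b$. Put $X_l=x_{i_l}$ and $S_l=S_{i_li_{l+1}}$. For $l\le m-2$, extending block $l$ by one step makes it non-tame, so
$$\sum_{i_l<k\le i_{l+1}}\frac1{\gamma_k}\ge\frac1{4(S_l+S_{l+1})}. \tag{8}$$

Let $J(t)$ be the least number of consecutive blocks that achieve displacement $t$:
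$$J(t)=\min\{j'-j:\ j<j',\ |X_{j'}-X_j|\ge t\},\qquad\min\emptyset=\infty .$$
By (6) and Cauchy–Schwarz, $J(t)\gtrsim t^2/S$. Put $t_0=C_*\sqrt{LS}$ with $C_*$ a large constant. Then $J(t)\ge4L\ge4$ for $t\ge t_0$.

**Claim.** If $t\ge t_0$, then $J(1.4t)\ge J(t)^2$.

We may assume that $J(1.4t)$ is finite. Let $j,j'$ attain it, and put $z=X_j$. By minimality, $|X_l-z|<1.4t$ for $j\le l<j'$. Sum (3) over $i_j\le k<i_{j'}$ and apply (7) to each block:
$$\sum_{i_j\le k<i_{j'}}\frac{(g_k^T(x_k-z))^2}{\gamma_k}\lesssim t^2J(1.4t)+L^2S\lesssim t^2J(1.4t). \tag{9}$$
The last inequality uses $t^2\ge LS$ and $J(1.4t)\ge L$.

Let $j''$ be the last index in $[j,j']$ with $|X_{j''}-z|\le0.4t$. Then $|X_{j'}-X_{j''}|\ge t$, so $j'-j''\ge J(t)$. Thus there are at least $J(t)-2\ge J(t)/2$ indices $l$ with $j''<l\le j'-2$.

For such $l$ and $i_l<k\le i_{l+1}$, (6) gives $|x_k-z|\ge0.4t-C\sqrt S\ge0.3t$ when $C_*$ is large. By strong convexity, again for large $C_*$,
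$$g_k^T(x_k-z)\ge\tfrac14|x_k-z|^2-(f(z)-f_k)\ge0.0225\,t^2-F\ge t^2/50 .$$

By Cauchy–Schwarz, the right sides of (8) for these $l$ sum to at least $(J(t)/2)^2/(8S)$. So the left side of (9) is $\gtrsim t^4J(t)^2/S$. Therefore $J(1.4t)\gtrsim C_*^2J(t)^2$, with an implied constant independent of $C_*$. This proves the claim for large $C_*$.

Now take $r=\lceil\log_2L\rceil$. The claim gives $J(1.4^rt_0)\ge4^{2^r}\ge4^L>b-a$, so $J(1.4^rt_0)=\infty$. Since $1.4<\sqrt2$, every $l$ satisfies
$$|X_l-x_a|<1.4^rt_0\le1.4\sqrt L\,t_0\lesssim L\sqrt S .$$
By (6), the same bound holds for the iterates inside the blocks. ∎

## 4. A potential relative to a frozen Hessian

Fix the constants
$$\mu=\frac{32e^{12}}{c_1(1-c_2)^2},\qquad\eta=\frac{c_1}{4\sqrt\mu}.$$
For $A\succ0$ and $g_k\ne0$, define
$$\Phi_k(A)=\mu\log\big(g_k^T(B_k+\mu A)^{-1}g_k\big)+2\mu\log\frac{\det(B_k+\mu A)}{\det(\mu A)}-\log\frac{\det B_k}{\det A}.$$

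The last two terms are a version of the Byrd–Nocedal potential [1], with the trace replaced by a regularized log-determinant. Dunagan–Harvey [3] and Vladu [18] used such determinants for other updates. The first term lets the potential also register progress in the gradient.

If $A,A'$ are within a factor $e^\rho$, then so are $B_k+\mu A$ and $B_k+\mu A'$. Hence, whatever the size of $B_k$,
$$|\Phi_k(A)-\Phi_k(A')|\lesssim n\rho . \tag{10}$$

Write $\Phi_k=\Phi_k(\nabla^2f(x_k))$ and $\lambda_k=\lambda(x_k)$. Then
$$2\mu\log\lambda_k+\Psi_k-Cn\ \le\ \Phi_k\ \le\ 2\mu\log\lambda_k+C(n+\Psi_k). \tag{11}$$
Indeed, the quadratic form in the first term lies between $\lambda_k^2/(\mu\prod_i(1+b_i/\mu))$ and $\lambda_k^2$. The upper bound follows at once. The lower bound follows from
$$\mu\log(1+b/\mu)-\log b\ge2\log(1+b/2)-\log b\ge|\log b|-2\log2 .$$

Finally, put
$$q_k=\frac{s_k^TB_ks_k}{s_k^TG_ks_k}=\frac{\delta_k^2}{\sigma_k\gamma_k}=\frac{\alpha_k\delta_k}{\sigma_k}.$$
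The classical determinant formula for BFGS reads $\det B_k/\det B_{k+1}=q_k$.

**Lemma 5.** Suppose $g_{k+1}\ne0$.

(a) If $(1-\eta)A\preceq\nabla^2f\preceq(1+\eta)A$ on $[x_k,x_{k+1}]$, then
$$\Phi_{k+1}(A)\le\Phi_k(A)-1-\tfrac12|\log q_k| .$$

(b) For every step,
$$\Phi_{k+1}\le\Phi_k-1-\tfrac12|\log q_k|+Cn(1+\delta_k).$$

*Proof.* Take any $A\succ0$, choose coordinates with $A=I$, and drop the index $k$. Let $M=B'+\mu I$. Then $M\succeq\mu I$ and $Ms=\mu s$. Put
$$\Gamma=\|g\|^2_{M^{-1}},\qquad\Gamma_+=\|g+y\|^2_{M^{-1}},\qquad w=\Gamma/\gamma .$$
Since $B+\mu I=M+gg^T/\gamma$,
$$\det(B+\mu I)=(1+w)\det M,\qquad g^T(B+\mu I)^{-1}g=\Gamma/(1+w).$$
Since $B_++\mu I=M+\hat y\hat y^T$,
$$\det(B_++\mu I)\le(1+|\hat y|^2/\mu)\det M,\qquad g_+^T(B_++\mu I)^{-1}g_+\le\Gamma_+ .$$
Therefore
$$\Phi_{k+1}(A)-\Phi_k(A)\le\mu\log(\Gamma_+/\Gamma)-\mu\log(1+w)+2|\hat y|^2+\log q . \tag{12}$$
From $Ms=\mu s$ we also get
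$$\|g+s\|_{M^{-1}}^2=\Gamma+(|s|^2-2\delta)/\mu . \tag{13}$$

(a) Here $y=s+e$ with $|e|\le\eta|s|$. This is the secant equation of the frozen Hessian with a perturbed right-hand side. Also $|\hat y|^2\le2$ and $\sigma\le2|s|^2$.

The first condition in (W) gives $(1-\eta)|s|^2\le2(1-c_1)\delta$. Since $\eta\le c_1/2$, it follows that $2\delta\ge(1+c_1/2)|s|^2$. Let $X=|s|^2/\Gamma$. By (13),
$$\|g+s\|^2_{M^{-1}}\le\Gamma\Big(1-\frac{c_1X}{2\mu}\Big),\qquad\text{and also}\qquad\|e\|^2_{M^{-1}}\le\frac{\Gamma\eta^2X}\mu .$$
Expanding $\Gamma_+$ and using $2\eta\sqrt{\mu X}\le1+\eta^2\mu X$,
$$\mu\log(\Gamma_+/\Gamma)\le-\tfrac{c_1}2X+2\eta\sqrt{\mu X}+\eta^2X\le1-\tfrac{c_1}4X .$$

Put $Z=\frac{c_1}4X+\mu\log(1+w)\ge0$. The right side of (12) is then at most $5-Z+\log q$. By (2),
$$q\le\frac{\sigma}{(1-c_2)^2\gamma}\le\frac{2Xw}{(1-c_2)^2}.$$
Now $X\le\frac8{c_1}e^{c_1X/8}$ and $w\le\frac2\mu(1+w)^{\mu/2}$. By the choice of $\mu$, we get $\log q\le Z/2-12$. Hence $\log q+\frac12|\log q|\le Z-6$, which proves (a).

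(b) Take $A=G_k$. Then $y=s$, $|s|^2=\sigma$ and $|\hat y|=1$. Cauchy–Schwarz gives $\Gamma\ge(g^Ts)^2/s^TMs=\delta^2/(\mu\sigma)$. Thus $q\le\mu w$, and (13) gives $\Gamma_+/\Gamma\le1+\sigma^2/\delta^2$. Consequently
$$\log q+\tfrac12|\log q|\le\tfrac32\log(\mu(1+w))\le C+\mu\log(1+w).$$
Since $\sigma/\delta\le2E_k$ by Lemma 4, (12) yields
$$\Phi_{k+1}(G_k)-\Phi_k(G_k)+\tfrac12|\log q|\le C(1+\delta).$$
The matrix $G_k$ is within a factor $E_k$ of both endpoint Hessians, so (10) completes the proof. ∎

## 5. Proof of Theorem 1

### Iterations

Let $K$ be any index with $\lambda_K>\varepsilon$, and put $\tau=\theta'/\log^2(K+2)$. By Theorem 3 and (S2), we can choose the constant $\theta'>0$ so that the following holds. Whenever $a\le b\le K$ and $f_a-f_b\le\tau$, all Hessians on the convex hull of $x_a,\dots,x_b$ lie between $(1-\eta)\nabla^2f(x_a)$ and $(1+\eta)\nabla^2f(x_a)$.

Split the first $K$ steps into epochs, the first starting at $0$. For an epoch starting at $a$, let $b\le K$ be maximal with $f_a-f_b\le\tau$.

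1. Apply Lemma 5(a) to steps $a,\dots,b-1$, with the frozen matrix $A=\nabla^2f(x_a)$.
2. Change $A$ to $\nabla^2f(x_b)$. By (10), this costs $O(n)$.
3. If $b<K$, apply Lemma 5(b) to step $b$, and start the next epoch at $b+1$.

Every epoch except possibly the last decreases $f$ by more than $\tau$. So there are at most $1+\Delta/\tau$ epochs. Summing and using (2),
$$K+\tfrac12\sum_{k<K}|\log q_k|\le\Phi_0-\Phi_K+Cn\big(1+\Delta\log^2(K+2)\big).$$
By (S3), $\log\lambda_0\le C(1+\Delta)$. Hence (11) gives
$$K+\sum_{k<K}|\log q_k|+\Psi_K\lesssim n+\Psi_0+\log\tfrac1\varepsilon+n\Delta\log^2(K+2). \tag{14}$$

If the last term is at most the sum of the other three, the right side is bounded by (1). Otherwise $K\lesssim n\Delta\log^2(K+2)$, which forces $\log(K+2)\lesssim\log(2+n\Delta)$. In both cases the left side of (14) is bounded by (1). This proves the iteration bound.

### Evaluations

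The standard search [8] keeps a bracket, initially $(0,\infty)$, and first tries $\alpha=1$. A trial that leaves $\Omega$ or violates the first condition of (W) becomes the upper end. A trial that violates only the second becomes the lower end. The search doubles $\alpha$ while the upper end is infinite, and bisects otherwise.

Let $\varphi(\alpha)=f(x_k-\alpha H_kg_k)$, and define $\bar\alpha$ by $\varphi'(\bar\alpha)=-c_2\gamma_k$. By convexity, the acceptable steps form a bounded nondegenerate interval with left end $\bar\alpha$. This interval stays inside the bracket, so the search terminates, at some $\alpha_k\ge\bar\alpha$.

The mean of $\varphi''$ on $[0,\bar\alpha]$ is at most $\gamma_k/\bar\alpha$. So Lemma 4 gives $\varphi''(\bar\alpha)\le E_k\gamma_k/\bar\alpha$. Put $\vartheta=(c_2-c_1)/(4E_k)$. Then
$$\vartheta\bar\alpha\sqrt{\varphi''(\bar\alpha)}\le\vartheta\sqrt{E_k\delta_k}\le\tfrac14 .$$
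By (S2), $\varphi''\le4E_k\gamma_k/\bar\alpha$ on $[\bar\alpha,(1+\vartheta)\bar\alpha]$. Hence $\varphi'\le-c_1\gamma_k$ there, and this whole interval is acceptable.

After $O(1+|\log\alpha_k|)$ trials, the search has either stopped or has a bracket $(u,2u)$ with $u\le\bar\alpha$. A further $O(\log(1/\vartheta))=O(1+\delta_k)$ bisections then suffice. By (2) and Lemma 4, $|\log\alpha_k|\le|\log q_k|+C(1+\delta_k)$. So iteration $k$ uses $O(1+\delta_k+|\log q_k|)$ evaluations.

Let $K+1$ be the first index with $\lambda_{K+1}\le\varepsilon$. Lemma 4 gives $|\log q_K|\le\Psi_K+2\delta_K+4$. Summing over $k\le K$ and using (2) and (14) proves the evaluation bound. ∎

### A consequence for linear programming

Let $A\in\mathbb R^{m\times d}$ have unit rows, and suppose that $\rho=\max_{|u|=1}\min_i(Au)_i>0$. Consider the strict feasibility problem $Au>0$. We use the objective of Chan-Hon-Tong's "self-concordant perceptron" [9], where it is minimized by Newton's method:
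$$f(v)=\tfrac12|A^Tv|^2-\sum_i\log v_i .$$

**Corollary 6.** Let $\ell=\log(2/\rho)$. A single BFGS run on $f$, from $v_0=m^{-1/2}\mathbf 1$ and $B_0=mI$, finds $u=A^Tv$ with $Au>0$ in $O(m^2\ell\log^2(2+m\ell))$ evaluations.

*Proof.* Write $\sum_iv_i=r\sqrt m/\rho$. We have $|A^Tv|\ge\rho\sum_iv_i$ and $f(v_0)\le\frac m2(1+\log m)$. With the AM–GM inequality, these give
$$f(v)-f(v_0)\ge m\big(\tfrac{r^2-1}2-\log r-\log\tfrac1\rho\big)\ge m\big(\tfrac{(r-1)^2}2-\log\tfrac1\rho\big).$$
So $\Delta\le m\ell$. All iterates have $r\le2/\rho$, and hence $v_i\le2\sqrt m/\rho^2$. Also $\Psi_0\le m\log2$.

Finally,
$$|(AA^Tv)_i-1/v_i|=|\partial_if(v)|\le\lambda(v)\sqrt{1+v_i^{-2}}.$$
Thus $\lambda(v)\le\rho^2/(3\sqrt m)$ implies $AA^Tv>0$. Now apply Theorem 1. ∎

## 6. Proof of Theorem 2

We glue hard quadratics at nested scales, in the spirit of Nemirovski and Yudin [11], and add one variable to make the result self-concordant. Notation in this section is independent of the previous ones, and all constants are absolute.

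### A family of functions

Let $\Omega=\{(t,z):t>0,\ z\in\mathbb R^{n-1}\}$ and $x_0=(1,0)$. Let $r_j=16^{-j-1}$, and let $\epsilon_0\le\frac12$ be a small constant.

Consider positive definite quadratics $Q_j(u)=\|u-a_j\|_{A_j}^2$ for $0\le j\le N$, with $Q_0(u)=|u|^2$. Call the sequence *slow* if
$$A_j\preceq A_{j+1}\preceq(1+\epsilon_0)A_j,\qquad\|a_{j+1}-a_j\|^2_{A_j}\le\epsilon_0^2r_j. \tag{15}$$

Put $W_j(t,z)=Q_j(z/t)+t^{-3/2}$. The triangle inequality gives $\sqrt{W_j}\le\sqrt{W_{j+1}}+\epsilon_0\sqrt{r_j}$. Hence
$$W_j\ge r_j\ \Longrightarrow\ W_{j+1}>2r_{j+1}. \tag{16}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. With $T=(41/r_N)^{2/3}$ and a large constant $C_0\ge1$, define
$$W=W_0+\sum_{j<N}\chi(W_j/r_j)(W_{j+1}-W_j),\qquad f=C_0\big(t^{3/2}W-\log t+t/T\big).$$

**Lemma 7.** For every slow sequence, $f$ is self-concordant and $f(x_0)-f^*\le C(N+1)$. The Hessian $\nabla^2f(x_0)$ does not depend on the sequence. Moreover, $f-f^*>1$ wherever $W_N>2r_N$.

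*Proof.* Fix a point $(t_0,z_0)$. Let $j$ be the first index below $N$ with $W_j\ge r_j$ at this point, or $j=N$ if there is none. By (16), near the point,
$$W=W_j+\chi(W_j/r_j)(W_{j+1}-W_j), \tag{17}$$
where the second term is absent if $j=N$. In particular $t^{3/2}W\ge1$, so $f\to\infty$ as $t\to0$.

Let $R=W_j(t_0,z_0)$ and $\Lambda=t_0^{3/2}R\ge1$. Introduce linear coordinates $(\tau,\zeta)$ by
$$t=t_0\tau,\qquad z=ta_j+t_0\sqrt R\,A_j^{-1/2}\zeta .$$
Our point has $\tau=1$ and $|\zeta|^2+1/\Lambda=1$. Up to an affine function, $t^{3/2}W_j-\log t+t/T$ equals $\Lambda\tau^{-1/2}|\zeta|^2-\log\tau$.

At our point, the third derivative of this function has operator norm $O(\Lambda)$. Its second derivative in the direction $(p,h)$ is
$$\Lambda\big(\tfrac34p^2|\zeta|^2-2p\,\zeta^Th+2|h|^2\big)+p^2\ \ge\ \tfrac\Lambda6\big(p^2|\zeta|^2+|h|^2\big)+p^2\ \ge\ \tfrac\Lambda6(p^2+|h|^2).$$

The second term of (17) vanishes near the point unless $j<N$ and $r_j\le R\le2r_j$. In that case its contribution to $t^{3/2}W$ is
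$$\Lambda\,\chi\Big(\frac R{r_j}\Big(\frac{|\zeta|^2}{\tau^2}+\frac{\tau^{-3/2}}\Lambda\Big)\Big)\,\tau^{-1/2}\big(\|\zeta-\tau v\|_{I+E}^2-|\zeta|^2\big),$$
where $|v|\le\epsilon_0$ and $|E|\le\epsilon_0$ by (15). The derivatives of order at most three of the last factor are $O(\epsilon_0)$. Those of the two middle factors are $O(1)$.

So for small $\epsilon_0$, the function $f/C_0$ has Hessian at least $\frac\Lambda{12}I$ and third derivative $O(\Lambda)$ at the point. Since $\Lambda\le\Lambda^{3/2}$, a large absolute $C_0$ makes $f$ self-concordant.

Near $x_0$ we have $W=W_0$, which gives the claim about the Hessian. At $(T,Ta_N)$, (16) gives $W=W_N=T^{-3/2}$. This point is therefore the minimizer, and
$$f-f^*=C_0\big[(t^{3/2}W-1)+(t/T-1-\log(t/T))\big],$$
where both terms are nonnegative. Hence $f(x_0)-f^*\le C_0\log T\le C(N+1)$.

If $f-f^*\le1$, then $t\ge T/e^2$ and $t^{3/2}W\le2$. So $W\le2e^3T^{-3/2}<r_N$. On the other hand, if $W_N>2r_N$, then (16) and (17) give $W\ge r_N$. ∎

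### The adversary

Let $m=\lfloor(n-1)/2\rfloor$. The adversary builds a slow sequence in phases. Each phase adds $h=O(\log n)$ quadratics and answers $m$ queries. The number of phases, and hence $N$ and $T$, is fixed in advance. Queries outside $\Omega$ reveal nothing and can be ignored.

The adversary keeps the following invariant: when a phase starts at index $j$, all earlier queries satisfy $W_j>2r_j$. By (16), later choices then do not change $f$ near those queries.

Condition (15) is invariant under affine changes of $u$. So during a phase we may use coordinates in which $Q_j(u)=|u|^2$. For orthonormal vectors $v_1,\dots,v_m$ and $\rho>0$, consider the chain quadratic (cf. [12, §2.1])
$$\mathcal C(u)=(v_1^Tu-\rho)^2+\sum_{i<m}(v_{i+1}^Tu-v_i^Tu)^2 .$$
The matrix $D$ of its quadratic part satisfies $0\preceq D\preceq4I$.

For $\kappa\ge0$, let $Q^\kappa$ be $|u|^2+\kappa\,\mathcal C(u)$ minus its minimum value. That value does not depend on the choice of the $v_i$. Write $Q^\kappa(u)=\|u-a^\kappa\|^2_{I+\kappa D}$. Comparing with the point $\rho\sum_iv_i$ gives
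$$|a^\kappa|^2+\kappa\,\mathcal C(a^\kappa)\le m\rho^2 . \tag{18}$$

For $0\le i\le h$, set
$$Q_{j+i}=Q^{\kappa_i},\qquad\kappa_i=\min\{4m^2,\ (1+\epsilon_0/4)^i-1\}.$$
Let $h_1=O(\log n)$ be the first $i$ with $\kappa_i=4m^2$. Choose $\rho^2=\epsilon_0^2r_{j+h_1}/(68m^3)$. Let $h\ge h_1$ be least with $2r_{j+h}<\rho^2/4$. Then $h=O(\log n)$, and $h$ depends only on $n$.

*The sequence is slow.* We have $\kappa_{i+1}-\kappa_i\le\frac{\epsilon_0}4(1+\kappa_i)$, so $(\kappa_{i+1}-\kappa_i)D\preceq\epsilon_0(I+\kappa_iD)$. For $i<h_1$, (18) gives
$$\|a_{j+i+1}-a_{j+i}\|_{A_{j+i}}^2\le17m^2\cdot4m\rho^2\le\epsilon_0^2r_{j+i}.$$
For $i\ge h_1$ the quadratic does not change.

*The answers are consistent.* Let $u_i$ be the value of $z/t$ at the $i$-th query of the phase, in the current coordinates. On receiving it, the adversary picks a unit vector $v_i$ orthogonal to $u_1,\dots,u_i$ and $v_1,\dots,v_{i-1}$. This is possible because $2m-1<n-1$.

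Then $v_l^Tu_i=0$ for all $l\ge i$. So $\mathcal C(u_i)$ and $\nabla\mathcal C(u_i)$ depend only on $v_1,\dots,v_i$. The same holds for the values and gradients of $W_0,\dots,W_{j+h}$ at the query.

By (18) with $\kappa=4m^2$,
$$|v_m^Ta_{j+h}-\rho|\le\sqrt{m\,\mathcal C(a_{j+h})}\le\rho/2 .$$
Since $v_m^Tu_i=0$, we get $Q_{j+h}(u_i)\ge|u_i-a_{j+h}|^2\ge\rho^2/4>2r_{j+h}$. By (16), all terms of $W$ with index at least $j+h$ vanish near the query. So the value and gradient of $f$ are already determined when the query is asked, and the invariant is preserved.

Run $p=\lfloor\Delta/(C'\log n)\rfloor$ phases with $C'$ a large constant, so that $N=ph$. By Lemma 7, $f(x_0)-f^*\le\Delta$, and $f-f^*>1$ at all $mp=\Omega(n\Delta/\log n)$ queries. ∎

## 7. Limits of the results

The analysis assumes exact arithmetic, and the constants are large and not optimized. The upper and lower bounds differ by logarithmic factors, and the lower bound covers only deterministic methods.

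On the strongly self-concordant subclass, the bounds of [7] can be smaller than (1), for example when $1\ll M^2\Delta\ll n$. They also include a superlinear phase, which we do not study. Corollary 6 shows that plain BFGS solves linear feasibility in polynomially many steps, but it does not compete with the fastest linear programming algorithms. Some regularity assumption is necessary, since BFGS can fail on nonsmooth convex functions [19] and on smooth nonconvex ones [10].
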